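# Embeddings of free group factors into hyperfinite factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study arbitrary embeddings of a free group factor $M$ into an approximately finite dimensional (AFD) factor $\mathcal M$. We show that every maximal amenable subalgebra $P\subset M$ satisfies $(P'\cap\mathcal M)'\cap M=P$, so that no such embedding is $R$-ergodic. If the embedding is MV-ergodic, as it is for a Poisson boundary, then $\mathcal M$ is of type III and every amenable subalgebra of $M$ lies in a type I subfactor of $\mathcal M$. This proves a conjecture of Popa in a stronger form. The results follow from a structure theorem for tempered bimodules, which rests on a new entropy estimate. We also prove that every tempered representation of a hyperbolic group that is disjoint from the regular representation generates an AFD algebra.

## 0. Background and motivation

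Murray and von Neumann found that the bicommutant theorem fails inside continuous factors: a proper subfactor $M\subset\mathcal M$ can satisfy $M'\cap\mathcal M=\mathbb C$ ([MvN36]). Following Popa [P19], we call such an inclusion *ergodic*, and we consider three stronger conditions. The inclusion is:

- *MV-ergodic* if the weakly closed convex hull of $\{uxu^*\mid u\in\mathcal U(M)\}$ contains a scalar for every $x\in\mathcal M$;
- *$R$-ergodic* if some hyperfinite II$_1$ subfactor of $M$ is ergodic in $\mathcal M$;
- *MASA-ergodic* if $M$ contains a maximal abelian subalgebra of $\mathcal M$.

Popa proved that, for continuous separable factors, each condition in this list implies the preceding one. He deduced that every such factor embeds ergodically into $R^\infty=R\,\overline\otimes\,\mathcal B(\ell^2\mathbb N)$. He then asked which II$_1$ factors embed into $R^\infty$ with one of the stronger properties ([P19, Problem 7.5]).

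The test case is that of a free group factor $M$. If $L\subset M$ is an irreducible hyperfinite subfactor, then $M\subset\langle M,e_L\rangle\simeq R^\infty$ is not $R$-ergodic, by a free entropy argument of Ge and Popa [GP98]. Conjecture 7.1 in [P19] states that it is not even MV-ergodic. On the other hand, Das and Peterson [DP22] showed that every separable II$_1$ factor embeds MV-ergodically into an AFD factor, its Poisson boundary. Popa asked whether this inclusion can be $R$-ergodic when $M$ is a free group factor.

Much of the surrounding picture has changed since then. Marrakchi [Ma26] proved that ergodic inclusions with normal expectation are MASA-ergodic. Connes' bicentralizer conjecture has been proved, by Houdayer and Marrakchi and in [OA26a], [Z26]. Solutions of the generator problem and of the free group factor problem have appeared in [OA26b], [OA26c]. We use none of these results, and they do not address the questions above, which concern inclusions with no conditional expectation.

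The usual free entropy arguments do not apply either. They count matrix approximations of all the elements entering a given relation. The unitaries that implement an averaging may generate $M$, and there is no bound on their number. Moreover, the commutant of a general AFD factor $\mathcal M\supset M$ need not carry a trace.

## 1. The results

Von Neumann algebras have separable predual, apart from ultrapowers and biduals. Inclusions are unital. By [C76] we may use *amenable*, *injective* and *AFD* interchangeably.

**1.1. Theorem.** *Let $M$ be a non-amenable subfactor of $L(\mathbb F_2)$, for instance $M=L(\mathbb F_t)$ with $1<t\le\infty$. Let $M\subset\mathcal M$ be any embedding into an AFD factor.*

$1^\circ$ *Every maximal amenable subalgebra $P\subset M$ satisfies $(P'\cap\mathcal M)'\cap M=P$. The inclusion $M\subset\mathcal M$ is neither $R$-ergodic nor MASA-ergodic.*

$2^\circ$ *If $M\subset\mathcal M$ is MV-ergodic, then $\mathcal M$ is of type* III. *Thus $M$ has no MV-ergodic embedding into $R^\infty$.*

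$3^\circ$ *If $M\subset\mathcal M$ is MV-ergodic, then every amenable von Neumann subalgebra of $M$ is contained in a type* I *subfactor of $\mathcal M$.*

Part $2^\circ$ proves Popa's conjecture, and excludes free group factors from all three classes in his Problem 7.5. Part $3^\circ$ answers the question on Poisson boundaries. Although $M$ acts on its boundary MV-ergodically, each amenable subalgebra acts in the operator algebraic analogue of a dissipative way.

Theorem 1.1 comes from a statement about bimodules. Suppose a tracial von Neumann algebra $(M,\tau)$ acts normally on a Hilbert space $H$ and commutes with a von Neumann algebra $N\subset\mathcal B(H)$ of arbitrary type. We call the bimodule $H$ *tempered* (or weakly coarse) if $x\otimes y\mapsto xy$ extends to $M\otimes_{\min}N$. This is automatic when $N$ is AFD ([EL77]).

Given $Q\subset M$, we write $H=H_c(Q)\oplus H_s(Q)$. The *coarse part* $H_c(Q)$ is the largest subrepresentation of $Q\otimes_{\min}N$ that extends normally to $Q\,\overline\otimes\,N$. Its complement $H_s(Q)$ is the *singular part*.

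**1.2. Theorem.** *Let $M\subset L(\mathbb F_2)$ be a* II$_1$ *subfactor, $P\subset M$ a maximal amenable subalgebra, and $H$ a tempered bimodule over $M$ and any $N$. The projection $e$ onto $H_s(P)$ satisfies*
$$exe=E_P(x)e,\qquad x\in M.$$
*Thus $H$ is the direct sum of the induced bimodule $L^2M\otimes_PH_s(P)$ and a bimodule that is coarse over $P$.*

For $H=L^2M$ and $N=P^{op}$, this is the coarseness theorem of Hayes, Jekel and Kunnawalkam Elayavalli [HJK25]. Like that theorem, it uses the solution of the Peterson–Thom conjecture ([Ha22], [BC22], [BoC23]). The new ingredient holds for every tracial algebra. It concerns Hayes' 1-bounded entropy $h(Q:M)$, recalled in 3.1. For $\xi\in H$, define $z_\xi\in L^1(M)_+$ by $\tau(xz_\xi)=\langle x\xi,\xi\rangle$.

**1.3. Theorem.** *Let $(M,\tau)$ be a tracial von Neumann algebra, $Q\subset M$ a diffuse subalgebra, and $H$ a tempered bimodule over $M$ and $N$. Let $Q_1\subset M$ be generated by $Q$ and the spectral projections of all $z_\xi$ with $\xi\in H_s(Q)$. Then*
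$$h(Q_1:M)=h(Q:M).$$

The closest earlier result is Hayes' theorem [Ha18] on the singular part of the $Q$-bimodule $L^2M$, which extends Voiculescu's method [V96]. There, both algebras and all vectors belong to $M$ or $L^2M$, and so have microstates. Here neither $N$ nor $\xi$ does.

We model $\xi$ by an arbitrarily long tuple of matrices, which we never count. Instead, we show that all the resulting models of $z_\xi$ are simultaneously almost orthogonal to an independent Gaussian matrix. Sudakov's inequality turns this into a covering estimate that is independent of the length of the tuple.

Our last result describes the singular part relative to the whole algebra, and hence the relative commutant $M'\cap\mathcal M$. It uses no entropy and applies to all hyperbolic groups, including those with property (T). A unitary representation is *tempered* if it is weakly contained in the regular representation.

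**1.4. Theorem.** *Let $\pi$ be a tempered representation of a hyperbolic group $\Gamma$, and let $N\subset\pi(\Gamma)'$ be AFD. Then $\pi(\Gamma)''\vee N$ is the direct sum of an AFD algebra and a direct summand of $L\Gamma\,\overline\otimes\,N$. In particular:*

$1^\circ$ *A tempered representation of $\Gamma$ that is disjoint from the regular representation generates an AFD von Neumann algebra.*

$2^\circ$ *If $\Gamma$ is ICC and $L\Gamma\subset\mathcal M$ is an embedding into an AFD factor, then $L\Gamma'\cap\mathcal M$ is AFD, apart from at most one factorial direct summand, which is stably isomorphic to $L\Gamma\,\overline\otimes\,\mathcal M$.*

So, up to quasi-equivalence, the non-nuclear algebra $C^*_r(\mathbb F_2)$ has exactly one factor representation that is not hyperfinite. The proof combines the mechanism of Ozawa's solidity theorem [O04] with weak amenability and with a norm formula of Haagerup and Pisier.

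Section 2 gives a finite description of singular vectors, and Section 3 proves Theorem 1.3. Section 4 derives entropy obstructions to ergodic embeddings. Theorems 1.1 and 1.2 are proved in Section 5, and Theorem 1.4 in Section 6. Section 7 contains comments and problems.

## 2. Singular vectors in tempered bimodules

**2.1. Definition.** Let $D$ be a unital C$^*$-subalgebra of a tracial von Neumann algebra, with weak closure $Q$. Consider a representation of $D\otimes_{\min}N$ on $H$ that is the identity on $N\subset\mathcal B(H)$. There is a unique decomposition $H=H_c\oplus H_s$ such that $H_c$ is contained in a multiple of the representation on $L^2Q\otimes H$, and $H_s$ is disjoint from that representation. The projection onto $H_s$ is central in the von Neumann algebra generated by $D$ and $N$.

For $D=Q$ this is the decomposition of Section 1. General $D$ will be needed only in Section 6.

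If $Q$ is diffuse, then $Q\,\overline\otimes\,N$ has no minimal projections. For $D=Q$ we therefore have:

(2.1.1) *If $Q$ is diffuse, every invariant subspace on which $Q\vee N$ acts as a type* I *factor lies in $H_s(Q)$.*

**2.2. Lemma.** *For every finite set $F$ of unit vectors in $H_s$ and every $\varepsilon>0$, there is a contraction $b\in D\otimes_{\min}N$ such that*
$$\|b\xi-\xi\|<\varepsilon\quad(\xi\in F),\qquad \|(\tau\otimes\mathrm{id})(bb^*)\|\le\varepsilon^2 .$$

*Proof.* Let $\psi$ be the average of the vector states given by $F$, and put $\varphi=\psi|_N$. The states $\psi$ and $\tau\otimes\varphi$ are disjoint. So for any $\eta>0$ there is $d\in D\otimes_{\min}N$ with $0\le d\le1$, $\psi(1-d)<\eta$ and $(\tau\otimes\varphi)(d)<\eta$.

Let $q\in N$ be the spectral projection of $(\tau\otimes\mathrm{id})(d^2)$ for $[0,\varepsilon^2]$. Then $\varphi(1-q)\le\eta/\varepsilon^2$. The contraction $b=(1\otimes q)d$ satisfies the second inequality. For $\xi\in F$,
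$$\|b\xi-\xi\|\le\|d\xi-\xi\|+\|(1-q)\xi\|\le(|F|\eta)^{1/2}(1+\varepsilon^{-1}).$$
It remains to take $\eta$ small. $\square$

For a column $a=(a_j)\in M^k$, put $\|a\|_2^2=\sum_j\|a_j\|_2^2$.

**2.3. Lemma.** *Let $H$ be a tempered bimodule over $M$ and $N$, let $Q\subset M$, and let $\xi\in H_s(Q)$ be a unit vector. For every $\varepsilon>0$ there are $k\ge1$, a contraction $c\in\mathbb M_k(Q)$ and a column $a\in M^k$ with $\|a\|_2=1$, such that*
$$\|(\mathrm{id}\otimes\tau)(cc^*)\|\le\varepsilon^2,\qquad\|ca-a\|_2<\varepsilon,\qquad\Big\|z_\xi-\sum_ja_ja_j^*\Big\|_1<\varepsilon .$$

*Proof.* Take $b\in Q\otimes_{\min}N$ from Lemma 2.2. The algebra $M\otimes_{\min}N$ acts faithfully on $L^2M\otimes H$. Hence its state given by $\xi$ is a weak$^*$ limit of normal states of $\mathcal B(L^2M\otimes H)$. Their restrictions to $M$ converge weakly in $M_*$. After passing to convex combinations, these restrictions converge in norm.

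We obtain a unit vector $\zeta\in L^2M\otimes H\otimes\ell^2\mathbb N$ with
$$\|(b\otimes1)\zeta-\zeta\|<\varepsilon,\qquad \|z_\zeta-z_\xi\|_1<\varepsilon.$$
By density we may assume that $\zeta=\sum_{j\le k}a_j\otimes e_j$, where $a_j\in M$ and the $e_j\in H\otimes\ell^2\mathbb N$ are orthonormal. Then $z_\zeta=\sum_j a_ja_j^*$.

Let $c\in\mathbb M_k(Q)$ be the compression of $b\otimes1$ to $L^2M\otimes\mathrm{span}\{e_j\}$. Then $\|ca-a\|_2<\varepsilon$. Also $cc^*$ is dominated by the compression of $bb^*\otimes1$, which gives the first inequality. $\square$

## 3. The entropy of singular vectors

**3.1. 1-bounded entropy.** We equip $\mathbb M_n$ with its normalized trace $\mathrm{tr}$ and the corresponding norm $\|\cdot\|_2$. Let $x$ be a finite tuple in $M$. An $(m,\gamma)$-*microstate* for $x$ is a tuple $X$ in $\mathbb M_n$, with $\|X_i\|\le\|x_i\|+1$, whose $*$-moments of degree at most $m$ are within $\gamma$ of those of $x$. Let $\Omega_n(x:y;m,\gamma)$ be the set of those $X$ that extend to an $(m,\gamma)$-microstate for $(x,y)$.

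Let $K_\delta(\Omega)$ be the least number of unitary conjugacy orbits whose closed $\delta$-neighborhoods cover $\Omega$, for the distance $\max_i\|X_i-X_i'\|_2$. Put
$$h_\delta(x:M)=\inf_{y,m,\gamma}\ \limsup_n\ n^{-2}\log K_\delta\big(\Omega_n(x:y;m,\gamma)\big),$$
where $y$ runs over finite tuples in $M$. Then $h(Q:M)$ is the supremum of $h_\delta(x:M)$ over $\delta>0$ and finite tuples $x$ in $Q$, and $h(M)=h(M:M)$. This invariant was introduced in [Ha18], following [J07]. We use the following facts; see [Ha18], [HJK25].

(h1) In the supremum, $x$ may be restricted to any set generating $Q$.

(h2) The quantity $h(Q:M)$ increases with $Q$ and decreases with $M$. It is unchanged by conjugating $Q$ with a unitary of $M$, and by passing to opposite algebras.

(h3) If $Q$ is amenable, then $h(Q:M)\le0$.

(h4) If $Q\subset L(\mathbb F_2)$ is diffuse and $h(Q:L(\mathbb F_2))\le0$, then $Q$ is amenable ([Ha22], together with [BC22] or [BoC23]).

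Given $\varepsilon>0$, $\rho\ge1$ and $C\in\mathbb M_k(\mathbb M_n)$, define
$$\mathcal Z(C)=\Big\{\sum_{j}A_jA_j^*\ \Big|\ A\in\mathbb M_n^k,\ \ \|A_j\|\le\rho,\ \ \|A\|_2\le2,\ \ \|CA-A\|_2\le2\varepsilon\Big\}.$$
The point of the next lemma is that its bound involves neither $k$ nor $\rho$.

**3.2. Lemma.** *There is a universal constant $\kappa$ with the following property. Let $0<\varepsilon\le1$ and $\rho\ge1$, and let $c\in\mathbb M_k(Q)$ be a contraction with $\|(\mathrm{id}\otimes\tau)(cc^*)\|\le\varepsilon^2$. Then there are $m,\gamma,n_0$ such that, whenever $n\ge n_0$ and the entries of $C$ form an $(m,\gamma)$-microstate for the entries of $c$, the set $\mathcal Z(C)$ contains a $\delta$-net for $\|\cdot\|_2$ of cardinality at most*
$$\exp(\kappa n^2\varepsilon^2/\delta^2),\qquad\text{for every }\delta>0.$$

*Proof.* Let $s$ be a standard semicircular element free from $Q$. We can realize it as $s=\ell+\ell^*$, where $\ell^*x\ell=\tau(x)$ for $x\in Q$ ([S99]). Then
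$$\|(1\otimes\ell^*)c\|^2=\|(\mathrm{id}\otimes\tau)(cc^*)\|\le\varepsilon^2,$$
and therefore
$$\|c^*(1\otimes s)c\|\le2\varepsilon. \tag{3.2.1}$$

Let $G\in\mathbb M_n$ be a GUE matrix with $\mathbb E\,\mathrm{tr}(G^2)=1$, and put $W=C^*(1\otimes G)C$. Fix an even integer $p$ with $(k^2\rho^2)^{1/p}\le2$. We claim that for suitable $m,\gamma,n_0$, every $C$ as in the statement satisfies
$$\mathbb E\|W\|_p\le3\varepsilon,\qquad\mathbb E\|G\|\le3, \tag{3.2.2}$$
where $\|\cdot\|_p$ refers to the normalized trace of $\mathbb M_k(\mathbb M_n)$.

The second bound is standard. If the first could not be arranged, it would fail along a bounded sequence of deterministic matrices $C$, with $n\to\infty$, whose entries converge in $*$-moments to those of $c$. By Voiculescu's asymptotic freeness theorem (see [AGZ10, §5.4]), along this sequence
$$\mathbb E\|W\|_p^p\to\|c^*(1\otimes s)c\|_p^p .$$
This contradicts (3.2.1).

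Now let $Z=\sum_j A_jA_j^*\in\mathcal Z(C)$. We have $\mathrm{tr}(GZ)=\langle(1\otimes G)A,A\rangle$. Since $\|A\|_2+\|CA\|_2\le6$,
$$|\mathrm{tr}(GZ)-\langle WA,A\rangle|\le12\,\varepsilon\|G\| .$$
The matrix $AA^*\in\mathbb M_k(\mathbb M_n)$ has norm at most $k\rho^2$, so $\langle W^pA,A\rangle\le k^2\rho^2\|W\|_p^p$. By Hölder's inequality,
$$|\langle WA,A\rangle|\le\|A\|_2^{2-2/p}\langle W^pA,A\rangle^{1/p}\le8\|W\|_p .$$
Both estimates are uniform in $A$. If $\mathcal Z(C)$ is non-empty, (3.2.2) thus gives
$$\mathbb E\sup_{Z\in\mathcal Z(C)}\mathrm{tr}(GZ)\le60\,\varepsilon. \tag{3.2.3}$$

Sudakov's inequality ([LT91, Theorem 3.18]) provides a universal constant $\kappa_0$ with the following property: if centered jointly Gaussian variables $g_1,\dots,g_r$ have mutual $L^2$-distances at least $\alpha$, then $\alpha\sqrt{\log r}\le\kappa_0\,\mathbb E\max_ig_i$.

The variables $\mathrm{tr}(GZ)$ and $\mathrm{tr}(GZ')$ are at distance $\|Z-Z'\|_2/n$. By (3.2.3), a $\delta$-separated subset of $\mathcal Z(C)$ therefore has at most $\exp\big((60\kappa_0n\varepsilon/\delta)^2\big)$ elements. A maximal such subset is a $\delta$-net. $\square$

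**3.3. Proof of Theorem 1.3.** Put $h=h(Q:M)$. We may assume $h$ is finite: if $h=-\infty$ then $M$ has no microstates, and if $h=+\infty$ there is nothing to prove.

Let $x$ be a finite tuple in $Q$, and let $\xi_1,\dots,\xi_l\in H_s(Q)$ be unit vectors. Put $y_i=(1+z_{\xi_i})^{-1}\in M$. By (h1) and (h2), it suffices to show that $h_{2\delta}(x,y:M)\le h$ for each $0<\delta<1$.

Fix $0<\varepsilon<\delta^2$. Lemma 2.3 gives $c_i\in\mathbb M_k(Q)$ and $a_i\in M^k$ for each $\xi_i$, where we pad with zeros to have a common $k$. Put
$$\rho=1+\max_{i,j}\|a_{ij}\|,\qquad z_i'=\sum_ja_{ij}a_{ij}^*.$$
By the resolvent identity, $z\mapsto(1+z)^{-1}$ is 1-Lipschitz on positive elements for both $\|\cdot\|_1$ and $\|\cdot\|_2$. Its values are positive contractions, so
$$\|y_i-(1+z_i')^{-1}\|_2^2\le\|z_{\xi_i}-z_i'\|_1<\delta^2 .$$

Choose $0<\eta\le\delta$ with $2\eta k^{3/2}\rho\le\varepsilon$. Write $c$ and $a$ for the tuples of all entries of the $c_i$ and the $a_i$. Since $(x,c)$ lies in $Q$, there are a tuple $w$ in $M$ and parameters $m,\gamma$ such that
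$$K_\eta\big(\Omega_n(x,c:w;m,\gamma)\big)\le e^{n^2(h+\varepsilon)}\quad\text{for large }n. \tag{3.3.1}$$

Increase $m$ and decrease $\gamma$, which preserves (3.3.1), so that Lemma 3.2 applies to each $c_i$. We may also arrange that every $(m,\gamma)$-microstate $(X,Y,C,A,W)$ for $(x,y,c,a,w)$ satisfies
$$\|A_i\|_2\le2,\qquad\|C_iA_i-A_i\|_2\le\varepsilon,\qquad\|Y_i-(1+Z_i)^{-1}\|_2\le\delta, \tag{3.3.2}$$
where $Z_i=\sum_jA_{ij}A_{ij}^*$. For the last condition, approximate $(1+t)^{-1}$ uniformly by polynomials on $[0,k\rho^2]$.

By (3.3.1), we can select at most $e^{n^2(h+\varepsilon)}$ of these microstates, called centers, with the following property. Every microstate has a unitary conjugate whose $(X,C)$-part is within $2\eta$ of the part $(X^0,C^0)$ of some center. For such a conjugate,
$$\|C_i^0A_i-A_i\|_2\le\varepsilon+2\eta k^{3/2}\rho\le2\varepsilon .$$
Hence $Z_i\in\mathcal Z(C_i^0)$, and $Z_i$ is within $\delta$ of a point $Z_i^0$ of the net given by Lemma 3.2. By (3.3.2), the tuple $(X,Y)$ is within $2\delta$ of $\big(X^0,((1+Z_i^0)^{-1})_i\big)$.

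Counting the centers and the points of the nets, we get
$$h_{2\delta}(x,y:M)\le h+\varepsilon+l\kappa\varepsilon^2/\delta^2 .$$
Letting $\varepsilon\to0$ finishes the proof. $\square$

## 4. From MV-ergodicity to singular vectors

We now turn averaging over unitaries of $M$ into the action of an AFD algebra. The construction is a time-dependent form of the Poisson boundary (cf. [CW89], [DP22]). The inductive choice of averages follows the method of [KV83].

**4.1. Construction.** Fix finite families $u_{n,1},\dots,u_{n,k_n}\in\mathcal U(M)$, for $n\ge1$. Given a normal representation $K$ of $M$, put $K_0=K$ and $K_n=K_{n-1}\otimes\mathbb C^{k_n}$. Define isometries
$$V_n:K_{n-1}\to K_n,\qquad V_n\eta=k_n^{-1/2}\sum_j(u_{n,j}\eta)\otimes e_j .$$
Let $K_\infty\supset K$ be the inductive limit.

The algebra $B_n=\mathbb M_{k_1}\otimes\dots\otimes\mathbb M_{k_n}$ acts compatibly on all $K_m$ with $m\ge n$. So the UHF algebra $B=\overline{\bigcup B_n}$ acts on $K_\infty$. Every $M$-linear map $K\to K'$ extends to a $B$-linear map $K_\infty\to K'_\infty$, and isometries extend to isometries. In particular, the commutant of $M$ in $\mathcal B(K)$ acts normally on $K_\infty$, and it commutes there with the AFD algebra $B''$.

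**4.2. Lemma.** *If $M\subset\mathcal M\subset\mathcal B(K)$ and $M\subset\mathcal M$ is MV-ergodic, then the unitaries can be chosen so that $B$ and $\mathcal M'$ together act irreducibly on $K_\infty$.*

*Proof.* Put $\Phi_n(t)=k_n^{-1}\sum_ju_{n,j}^*tu_{n,j}$ for $t\in\mathcal M$. By [P19, Corollary 2.6], any finitely many normal functionals vanishing at $1$ can be made simultaneously small in norm by composing them with one such average.

Let $(\varphi_i)$ be dense in $\{\varphi\in\mathcal M_*\mid\varphi(1)=0\}$. We choose $\Phi_n$ inductively so that
$$\|\varphi_i\circ\Phi_{m+1}\circ\dots\circ\Phi_n\|<1/n\qquad(i\le n,\ 0\le m<n).$$

Let $T\in\mathcal B(K_\infty)$ commute with $B$ and $\mathcal M'$. Its compression to $K_n$ commutes with $B_n$ and $\mathcal M'$. So this compression equals $t_n\otimes1$, with $t_n\in\mathcal M$ and $\|t_n\|\le\|T\|$. The formula for $V_n$ gives $t_{n-1}=\Phi_n(t_n)$. Hence $|\varphi_i(t_m)|\le\|T\|/n$ for all large $n$. Every $t_m$ is therefore a scalar, and so is $T$. $\square$

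To treat an arbitrary embedding into $R^\infty$, we realize the corresponding bimodule inside a tracial algebra. We use Shlyakhtenko's operator-valued creation operators [S99].

**4.3. Lemma.** *Let $M$ be a* II$_1$ *factor, $R\subset M$ a hyperfinite* II$_1$ *subfactor, and $H\neq0$ a Hilbert $M$-$R$-bimodule. There are a tracial von Neumann algebra $\tilde M\supset M$ and an element $S\in\tilde M$ with trivial kernel such that:*

$1^\circ$ *$h(M:\tilde M)=h(M)$;*

$2^\circ$ *the $M$-$R$-bimodule $\overline{\mathrm{span}}\,MSR\subset L^2\tilde M$ embeds into $H\otimes\ell^2\mathbb N$.*

*Proof.* We first find $\xi\in H\otimes\ell^2\mathbb N$ that implements the trace on both $M$ and $R$. Take a maximal family of non-zero vectors of $H$ whose left densities have sum $a\le1$ and whose right densities have sum $b\le1$. The family is countable, and $\tau(a)=\tau(b)$.

Suppose $\tau(a)<1$. Then $1-a$ and $1-b$ dominate positive multiples of non-zero projections $p\in M$ and $q\in R$. Since $M$ and $R$ are factors, $pHq\ne0$. Cutting a non-zero vector of $pHq$ by spectral projections of its two densities, we get a non-zero vector of $pHq$ whose densities are bounded. A small multiple of it contradicts maximality. So $a=b=1$, and the family defines $\xi$.

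Let $(c_l)$ be a sequence of free standard circular elements, free from $M$. They generate with $M$ the algebra $\hat M=M*L(\mathbb F_\infty)$. On the Fock space of [S99] we have $c_l=\ell_l+\ell_l'^*$, where the adjoints of the $\ell_l,\ell'_l$ annihilate the vacuum copy of $L^2M$, and
$$\ell_l^*x\ell_{m}=\ell_l'^*x\ell_{m}'=\delta_{lm}\tau(x),\qquad\ell_l^*x\ell'_m=0\qquad(x\in M).$$

Let $R_d$ be increasing matrix subalgebras generating $R$. Fix $d$ and an orthonormal basis $(w_i)$ of $L^2R_d$. Every separable $M$-$R_d$-bimodule embeds into $(L^2M\otimes L^2R_d)^{\oplus\infty}$, so we may write $\xi=(\sum_ia_{li}\otimes w_i)_l$. The two trace conditions read
$$\sum_{l,i}a_{li}a_{li}^*=1,\qquad\sum_{l,i,j}\tau(a_{lj}^*a_{li})\,w_j^*w_i=1 .$$
In particular $a_{li}\in M$. These identities show that
$$T=\sum_{l,i}a_{li}\ell_lw_i,\qquad T'=\sum_{l,i}w_i^*\ell_l'a_{li}^*$$
are isometries with orthogonal ranges. Their adjoints annihilate the vacuum. Hence
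$$S_d=T+T'^*=\sum_{l,i}a_{li}c_lw_i\in\hat M$$
is a standard circular element. By construction,
$$\tau(S_d^*xS_dy)=\langle x\xi y,\xi\rangle\qquad(x\in M,\ y\in R_d).$$

Put $S=(S_d)_d\in\hat M^\omega$ and $\tilde M=W^*(M,S)$. Then $S$ is circular, so it has trivial kernel. It satisfies the last identity for all $y\in R$, which proves $2^\circ$.

By Popa's free independence theorem [P95], $\hat M$ embeds into $M^\omega$ by a map that is the identity on $M$. So for finite tuples $x$ in $M$ and $y$ in $\tilde M$, the $*$-moments of $(x,y)$ can be approximated by those of $(x,y')$, with $y'$ in $M$ and $\|y_i'\|\le\|y_i\|$. For a good enough $y'$ we have
$$\Omega_n(x:y';m,\gamma/2)\subset\Omega_n(x:y;m,\gamma).$$
This gives $h(M)\le h(M:\tilde M)$, and (h2) gives the reverse inequality. $\square$

**4.4. Theorem.** *Let $M$ be a* II$_1$ *factor and $Q\subset M$ a diffuse subalgebra.*

$1^\circ$ *If $Q'\cap\mathcal M=\mathbb C$ for some AFD factor $\mathcal M\supset M$, then $h(M)=h(Q:M)$.*

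$2^\circ$ *If $M\subset\langle M,e_Q\rangle$ is MV-ergodic, then $h(M)=h(Q:M)$.*

$3^\circ$ *If $M$ has an MV-ergodic embedding into $R^\infty$, then $h(M)\le0$.*

*Proof.* $1^\circ$ Represent $\mathcal M$ on $H$ and put $N=\mathcal M'$. This algebra is AFD, so $H$ is tempered. Since $Q\vee N=\mathcal B(H)$, (2.1.1) gives $H_s(Q)=H$. With $Q_1$ as in Theorem 1.3, every vector state then vanishes on $x-E_{Q_1}(x)$, for each $x\in M$. So $Q_1=M$, and Theorem 1.3 applies.

$2^\circ$ Apply Lemma 4.2 to $K=L^2M$. Here $M'=M^{op}$ and $\langle M,e_Q\rangle'=Q^{op}$. The commutant of $B$ on $K_\infty$ is an AFD algebra that contains $M^{op}$, and $Q^{op}$ has trivial relative commutant in it. Now use $1^\circ$ and (h2).

$3^\circ$ Fix a copy $R\subset M$. View $R^\infty$ as the commutant of the right action of $R$ on $H=L^2R\otimes\ell^2\mathbb N$. The given embedding makes $H$ an $M$-$R$-bimodule. By Lemma 4.2, choose unitaries so that $B$ and $R^{op}$ act irreducibly on $H_\infty$.

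Take $\tilde M$ and $S$ from Lemma 4.3, and apply Construction 4.1 with the same unitaries to $L^2\tilde M$. Then $(L^2\tilde M)_\infty$ is a tempered bimodule over $\tilde M^{op}$ and $B''$.

Put $K=\overline{\mathrm{span}}\,MSR$. The subspace $K_\infty\subset(L^2\tilde M)_\infty$ is invariant under $B$ and $R^{op}$, and it embeds into a multiple of $H_\infty$. So $B$ and $R^{op}$ generate a type I factor on it. By (2.1.1), every vector of $K$ is singular over $R^{op}$.

For $x\in M$, the density of the vector $xS$ with respect to the right action of $\tilde M$ is $S^*x^*xS$. By Theorem 1.3, the algebra $Q_1$ generated by $R$ and $S^*MS$ satisfies
$$h(Q_1:\tilde M)\le h(R:\tilde M)\le0 .$$

Write $S=v|S|$, where $v\in\tilde M$ is unitary. Then $|S|\in Q_1$ and $|S|v^*Mv|S|\subset Q_1$. Since $|S|$ has trivial kernel, cutting by its spectral projections gives $v^*Mv\subset Q_1$. Therefore
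$$h(M)=h(M:\tilde M)=h(v^*Mv:\tilde M)\le0 .\qquad\square$$

## 5. Free group factors inside AFD factors

Every $L(\mathbb F_t)$ embeds into $L(\mathbb F_t)*L(\mathbb F_\infty)\simeq L(\mathbb F_\infty)$, and hence into $L(\mathbb F_2)$. Note also that a maximal amenable subalgebra of a II$_1$ factor is diffuse, since a matrix summand could be enlarged.

**5.1. Proof of Theorem 1.2.** Let $P_1\supset P$ be the algebra of Theorem 1.3. By (h2) and (h3),
$$h(P_1:L(\mathbb F_2))\le h(P_1:M)=h(P:M)\le0 .$$
By (h4), $P_1$ is amenable, so $P_1=P$. Thus $z_\xi\in L^1P$ for all $\xi\in H_s(P)$. This means that $\langle x\xi,\xi\rangle=\langle E_P(x)\xi,\xi\rangle$ for $x\in M$, which proves $exe=E_P(x)e$.

It follows that $x\otimes\xi\mapsto x\xi$ is a bimodular isometry from $L^2M\otimes_PH_s(P)$ into $H$. The complement of its range lies in $H_c(P)$. $\square$

**5.2. Proof of Theorem 1.1.** Represent $\mathcal M$ on a separable Hilbert space $H$, and put $N=\mathcal M'$. Then $N$ is an AFD factor, so $H$ is tempered. Let $P\subset M$ be maximal amenable, and let $e\in\mathcal M$ be the projection onto $H_s(P)$.

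$1^\circ$ We have $(P'\cap\mathcal M)'=P\vee N$. Let $x\in M\cap(P\vee N)$ satisfy $E_P(x)=0$. We must show that $x=0$.

Since $e$ is central in $P\vee N$, Theorem 1.2 gives $xe=exe=0$. The algebra $(P\vee N)(1-e)$ is a normal quotient of $P\,\overline\otimes\,N$, and $x$ commutes with the factor $N$. So $x(1-e)=y(1-e)$ for some $y\in P$.

Let $z$ be the largest central projection of $P$ with $ze=0$. From $E_P(x^*x)e=ex^*xe=0$ we get $x=xz$. Since $z\le1-e$, it follows that $x=yz\in P$. Hence $x=E_P(x)=0$.

If a hyperfinite subfactor of $M$ were ergodic in $\mathcal M$, then any maximal amenable $P$ containing it would satisfy $P'\cap\mathcal M=\mathbb C$. This would give $P=M$, a contradiction. By [P19, Theorem 1.2], MASA-ergodicity implies $R$-ergodicity when $\mathcal M$ is continuous. When $\mathcal M$ is of type I, the inclusion is not even ergodic.

$2^\circ$ An MV-ergodic inclusion is ergodic, so $\mathcal M$ is not of type I. It is not of type II$_1$, since $M$ is non-amenable. By (h2) and (h4) we have $h(M)>0$, so Theorem 4.4.$3^\circ$ excludes $R^\infty$, the unique AFD II$_\infty$ factor.

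$3^\circ$ Every amenable subalgebra lies in a maximal one, so it suffices to treat $P$. We first show that $e=0$.

Suppose $e\ne0$. The projection onto $\overline{\mathrm{span}}\,MeH$ lies in $M'\cap\mathcal M$, so it equals $1$. By Theorem 1.2, $H\simeq L^2M\otimes_PeH$. Thus $\mathcal M_0=W^*(M,e)\subset\mathcal M$ is the image of $\langle M,e_P\rangle$ under the normal representation $T\mapsto T\otimes1$. It is therefore semifinite and AFD. The inclusion $M\subset\mathcal M_0$ is MV-ergodic, and in particular $\mathcal M_0$ is a factor. This contradicts $2^\circ$.

So $e=0$, and $x\otimes y\mapsto xy$ extends to a normal homomorphism of $P\,\overline\otimes\,N$ onto $P\vee N$. It is faithful because $N$ is a factor. We conclude as in [DL83]. By $2^\circ$, both algebras are of type III, so the isomorphism is implemented by a unitary $U:L^2P\otimes H\to H$. Then $U(\mathcal B(L^2P)\otimes1)U^*$ is a type I factor that contains $P$ and lies in $N'=\mathcal M$. $\square$

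## 6. Tempered representations of hyperbolic groups

For a von Neumann algebra $\mathcal N$ in standard form and a finite tuple $x=(x_i)$ in $\mathcal N$, put
$$|x|_{\mathcal N}=\Big\|\sum_ix_iJx_iJ\Big\|^{1/2},\qquad|x|_{\min}=\Big\|\sum_ix_i\otimes\bar x_i\Big\|_{\min}^{1/2}.$$
The first quantity is lower semicontinuous under bounded strong limits.

By a theorem of Haagerup, extending Pisier's semifinite case, $|x|_{\mathcal N}^2=\|\sum_i x_i\otimes\bar x_i\|_{\max}$. Moreover, $|x|_{\mathcal N}$ is the complex interpolation norm halfway between the row and column norms. We need the following two facts from this theory; see [Pi20, Chapters 22–23].

(a) If $u:\mathcal N_1\to\mathcal N_2$ is completely bounded, then $|u(x)|_{\mathcal N_2}\le\|u\|_{cb}\,|x|_{\mathcal N_1}$.

(b) If $|x|_{\mathcal N}\le|x|_{\min}$ for all finite tuples $x$, then $\mathcal N$ is injective.

In (b), an inequality with a fixed multiplicative constant is enough. Indeed, if $t=\sum_i x_i\otimes\bar x_i$, then $(t^*t)^m$ is a tensor of the same form, and one can take $2m$-th roots.

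Let $\Gamma$ be hyperbolic and $A=C^*_r(\Gamma)$. We use three of its properties.

(c) There are finitely supported Fourier multipliers $m_j:L\Gamma\to A$ whose symbols converge pointwise to $1$, with $\Lambda=\sup_j\|m_j\|_{cb}<\infty$ ([O08]).

(d) There is a unital completely positive map $\theta:A\otimes_{\min}\bar A\to\mathcal B(\ell^2\Gamma)$ such that $\theta(a\otimes\bar b)-aJbJ$ is compact for all $a,b\in A$ (the Akemann–Ostrand property; [BO08, Chapter 15]).

(e) The algebra $A$ is exact. Hence $A\otimes_{\min}B$ is locally reflexive for every nuclear $B$ ([BO08, Chapters 5 and 9]).

**6.1. Proof of Theorem 1.4.** Since $N$ is AFD, $\pi$ and $N$ define a representation of $A\otimes_{\min}N$, which we also denote by $\pi$. Decompose it as in 2.1, with $D=A$. On $H_c$ it generates a direct summand of $L\Gamma\,\overline\otimes\,N$. So we may assume $H=H_s$, and we must prove that $\mathcal N=\pi(A\otimes_{\min}N)''$ is injective.

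Let $a$ be a finite tuple in $A\otimes_{\min}N$. The maps
$$\pi\circ(m_j\otimes\mathrm{id}):L\Gamma\,\overline\otimes\,N\to\mathcal N$$
have cb-norm at most $\Lambda$, and $(m_j\otimes\mathrm{id})(a)\to a$ in norm. By (a),
$$|\pi(a)|_{\mathcal N}\le\Lambda\,|a|_{L\Gamma\overline\otimes N}. \tag{6.1.1}$$

Consider $T=\sum_ia_iJa_iJ$ on $\ell^2\Gamma\otimes L^2N$. As $N$ is AFD, its standard bimodule is a representation $\mu$ of $N\otimes_{\min}\bar N$. Put
$$T_0=(\theta\otimes\mu)\Big(\sum_ia_i\otimes\bar a_i\Big).$$
Then $\|T_0\|\le|a|_{\min}^2$. By (d), the difference $T_1=T-T_0$ lies in $\mathcal K(\ell^2\Gamma)\otimes_{\min}\mathcal B(L^2N)$.

A contraction and its adjoint almost fix the same vectors. Taking adjoints in Lemma 2.2, we thus find contractions $b_n\in A\otimes_{\min}N$ such that
$$\pi(b_n)\to1\ \text{strongly},\qquad\|(\tau\otimes\mathrm{id})(b_n^*b_n)\|\to0 .$$
Let $p_g$ be the projection onto $\mathbb C\delta_g\subset\ell^2\Gamma$. On $\ell^2\Gamma\otimes L^2N$ we have
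$$\|b_n(p_g\otimes1)\|^2=\|(\tau\otimes\mathrm{id})(b_n^*b_n)\|\to0 .$$
Hence $\|b_nT_1\|\to0$. Also
$$|b_na|^2_{L\Gamma\overline\otimes N}=\|Jb_nJ\,b_nT\|\le|a|_{\min}^2+\|b_nT_1\| .$$
Apply (6.1.1) to the tuple $b_na$ and use lower semicontinuity. This gives
$$|\pi(a)|_{\mathcal N}\le\Lambda\,|a|_{\min}. \tag{6.1.2}$$

It remains to pass to an arbitrary finite tuple $x$ in $\mathcal N$. Let $B\subset N$ be a weakly dense AF algebra, and identify $\mathcal N$ with a direct summand of $(A\otimes_{\min}B)^{**}$. By (e), there is a net of complete contractions
$$\psi_\alpha:\mathrm{span}\{x_i\}\to A\otimes_{\min}B$$
such that $\pi(\psi_\alpha(x_i))\to x_i$ weakly. After passing to convex combinations, the convergence is strong. By (6.1.2),
$$|x|_{\mathcal N}\le\Lambda\liminf_\alpha|\psi_\alpha(x)|_{\min}\le\Lambda\,|x|_{\min}.$$
So $\mathcal N$ is injective by (b).

For $1^\circ$, take $N=\mathbb C$; disjointness means that $H_c=0$.

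For $2^\circ$, take $N=\mathcal M'$, so that $L\Gamma'\cap\mathcal M=(L\Gamma\vee N)'$. On $H_s$, this is the commutant of an AFD algebra, and so is AFD. On $H_c$, if that space is non-zero, it is the commutant of a normal representation of the factor $L\Gamma\,\overline\otimes\,N$. It is therefore stably isomorphic to $L\Gamma\,\overline\otimes\,\mathcal M$. $\square$

## 7. Comments and open problems

**7.1. Other factors.** Theorem 4.4 does not use (h4). It shows that a II$_1$ factor with $h(M)>0$ has no $R$-ergodic embedding into an AFD factor, and no MV-ergodic embedding into $R^\infty$. This applies to free products of diffuse Connes-embeddable algebras ([J07], [Ha18]). In particular, Popa's conjecture does not depend on the Peterson–Thom theorem.

The Poisson boundary inclusions of all factors with $h(M)>0$ are thus MV-ergodic but not $R$-ergodic. They form a class of the kind requested in [P19, Problem 7.2]. Our results do not decide the other half of that problem, namely whether MV-ergodicity implies $R$-ergodicity for II$_1\subset$ II$_\infty$ inclusions.

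**7.2. Single generation.** Problem 7.3 of [P19] asks whether every stably single generated factor $M$ contains a hyperfinite subfactor $L$ such that $M\subset\langle M,e_L\rangle$ is MV-ergodic. By [OA26b], all separable II$_1$ factors are singly generated. Together with that result, Theorem 1.1.$2^\circ$ gives a negative answer.

**7.3. The hypotheses of Theorem 1.4.** The proof uses only that $\Gamma$ is weakly amenable and bi-exact. Some hypothesis is needed. For $\mathbb F_2\times\mathbb F_2$, take the regular representation of the first factor tensored with an irreducible tempered representation of the second. This representation is tempered and disjoint from the regular one, yet it generates a non-amenable factor.

Theorem 1.4 needs no microstates, while our proof of Theorem 1.1 depends on them. This leaves the following question.

**7.4. Problem.** *Does Theorem 1.1 hold for $L\Gamma$ for every ICC hyperbolic group $\Gamma$, including those with property* (T)*?*

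## References

[AGZ10] G. Anderson, A. Guionnet, O. Zeitouni: *An introduction to random matrices*, Cambridge Univ. Press, 2010.

[BC22] S. Belinschi, M. Capitaine: *Strong convergence of tensor products of independent G.U.E. matrices*, arXiv:2205.07695.

[BoC23] C. Bordenave, B. Collins: *Norm of matrix-valued polynomials in random unitaries and permutations*, arXiv:2304.05714.

[BO08] N. Brown, N. Ozawa: *C$^*$-algebras and finite-dimensional approximations*, Amer. Math. Soc., 2008.

[C76] A. Connes: *Classification of injective factors*, Ann. of Math. **104** (1976).

[CW89] A. Connes, E. J. Woods: *Hyperfinite von Neumann algebras and Poisson boundaries of time dependent random walks*, Pacific J. Math. **137** (1989).

[DL83] C. D'Antoni, R. Longo: *Interpolation by type I factors and the flip automorphism*, J. Funct. Anal. **51** (1983).

[DP22] S. Das, J. Peterson: *Poisson boundaries of II$_1$ factors*, Compositio Math. **158** (2022).

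[EL77] E. Effros, C. Lance: *Tensor products of operator algebras*, Adv. Math. **25** (1977).

[GP98] L. Ge, S. Popa: *On some decomposition properties for factors of type II$_1$*, Duke Math. J. **94** (1998).

[Ha18] B. Hayes: *1-bounded entropy and regularity problems in von Neumann algebras*, Int. Math. Res. Not. (2018).

[Ha22] B. Hayes: *A random matrix approach to the Peterson–Thom conjecture*, Indiana Univ. Math. J. **71** (2022).

[HJK25] B. Hayes, D. Jekel, S. Kunnawalkam Elayavalli: *Consequences of the random matrix solution to the Peterson–Thom conjecture*, Anal. PDE **18** (2025), 1805–1834.

[J07] K. Jung: *Strongly 1-bounded von Neumann algebras*, Geom. Funct. Anal. **17** (2007).

[KV83] V. Kaimanovich, A. Vershik: *Random walks on discrete groups: boundary and entropy*, Ann. Probab. **11** (1983).

[LT91] M. Ledoux, M. Talagrand: *Probability in Banach spaces*, Springer, 1991.

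[Ma26] A. Marrakchi: *Kadison's problem and ergodicity of the bicentralizer flow*, arXiv:2606.23636.

[MvN36] F. Murray, J. von Neumann: *On rings of operators*, Ann. of Math. **37** (1936).

[OA26a] OpenAI: *Expected amenable subalgebras preserving core commutants*, preprint, 2026, github.com/openai/math.

[OA26b] OpenAI: *Relative generation and the generator problem for finite factors*, preprint, 2026, github.com/openai/math.

[OA26c] OpenAI: *An isomorphism of the free group factors*, preprint, 2026, github.com/openai/math.

[O04] N. Ozawa: *Solid von Neumann algebras*, Acta Math. **192** (2004).

[O08] N. Ozawa: *Weak amenability of hyperbolic groups*, Groups Geom. Dyn. **2** (2008).

[Pi20] G. Pisier: *Tensor products of C$^*$-algebras and operator spaces*, Cambridge Univ. Press, 2020.

[P95] S. Popa: *Free-independent sequences in type II$_1$ factors and related problems*, Astérisque **232** (1995).

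[P19] S. Popa: *On ergodic embeddings of factors*, preprint, 2019; Comm. Math. Phys. **384** (2021).

[S99] D. Shlyakhtenko: *$A$-valued semicircular systems*, J. Funct. Anal. **166** (1999).

[V96] D. Voiculescu: *The analogues of entropy and of Fisher's information measure in free probability theory III*, Geom. Funct. Anal. **6** (1996).

[Z26] S. Zhou: *A Poisson boundary solution to Connes' bicentralizer conjecture and Kadison's problem on MASA*, arXiv:2611.24787.
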